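\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbf R}
\newcommand{\bC}{\mathbf C}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cH}{\mathcal H}
\newcommand{\sltwo}{\mathfrak{sl}_2(\bR)}
\newcommand{\e}{\epsilon}
\newcommand{\ol}{\overline}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\Tr}{Tr}
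\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[The Fried conjecture for locally homogeneous manifolds]{Analytic torsion, dynamical zeta function, and the Fried conjecture for locally homogeneous manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{58J52, 37C30, 53C30, 22E40, 11F72}
\keywords{Analytic torsion, dynamical zeta function, Fuller index, locally homogeneous manifold}

\begin{abstract}
Fried conjectured in 1987 that, on a closed locally homogeneous Riemannian manifold with an acyclic unitarily flat bundle, the zeta function of the geodesic flow takes at zero the value $\tau^2$, where $\tau$ is the analytic torsion. This is known for locally symmetric spaces of reductive type. We prove it for every invariant metric on $\Gamma\bs G/L$, where $G$ is connected and reductive and $L$ is any compact connected subgroup. For an arbitrary closed locally homogeneous manifold, we prove that after passing to a finite cover the value is $\tau^{2\e}$, with an explicit sign $\e$. We show by examples that neither the sign nor the cover can be omitted. In particular, the conjecture is false in its original generality.
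\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

This article deals with the relation between analytic torsion and closed geodesics on closed locally homogeneous Riemannian manifolds, with no assumption on the curvature.

The analytic torsion was introduced by Ray and Singer \cite{RS}. By the work of Cheeger \cite{Ch}, M\"uller \cite{Mu78,Mu93} and Bismut--Zhang \cite{BZ}, it agrees with the Reidemeister torsion. Milnor \cite{Mi68} found that the torsion of a mapping torus is a value of a dynamical zeta function, and Fried \cite{Fr86a} obtained such a formula for the geodesic flow of a hyperbolic manifold. Fried then conjectured \cite[p.~66]{Fr87} that the formula holds on all closed locally homogeneous manifolds.

For locally symmetric spaces of reductive type, the conjecture was proved by Shen \cite{Sh18}, who built on work of Moscovici and Stanton \cite{MS}. In \cite{Sh21}, Shen extended his theorem to the non-unitary twists which come from representations of the ambient group. A later variant of the conjecture concerns Anosov flows. For this variant, see \cite{DGRS}, and the recent counterexamples of Becker and Lawton \cite{BL}, whose metrics have variable negative curvature.

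Here we return to the homogeneous conjecture. We prove it for reductive groups, we show that it needs two corrections in general, and we prove the corrected statement. Although our twists are unitary, the proof depends on the non-unitary theorem of \cite{Sh21}.

\subsection{The analytic torsion}
Let $F$ be an acyclic flat bundle on a closed manifold $M$. Assume that $F$ is unimodular, and take a Hermitian metric on $F$ which induces a flat metric on $\det F$. If $\Box_i$ is the Hodge Laplacian in degree $i$, set
\begin{equation}
\tau(M,F)=\prod_i\det(\Box_i)^{(-1)^ii/2}.
\end{equation}
By \cite{Mu93,BZ}, this is the Reidemeister torsion, normalised so that a circle with holonomy $A$ has torsion $|\det(1-A)|^{-1}$. If $F$ is unitary and $M$ is orientable of even dimension, then $\tau(M,F)=1$ \cite{RS}.

\subsection{The dynamical zeta function}
Let $Z$ be a closed locally homogeneous Riemannian manifold, with sphere bundle $SZ$, and let $F$ be a flat bundle on $Z$ with holonomy $\rho$. The metric is real analytic, so the lengths of the closed geodesics form a discrete set. The closed geodesics of length $\ell$ in a free homotopy class $[\gamma]$, possibly the trivial one, may form a singular set. Following Fried, we count them by their Fuller index $i(\ell,[\gamma])\in\mathbf Q$ (see Section \ref{sFuller}), and we set
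\begin{equation}\label{eqR}
R_F(\sigma)=\exp\Big(\sum_{\ell>0}e^{-\sigma\ell}\sum_{[\gamma]}i(\ell,[\gamma])\Tr\rho(\gamma)\Big).
\end{equation}
On an odd dimensional locally symmetric space of reductive type, this is the Ruelle zeta function of \cite{Sh18,Sh21}.

For $F$ unitary and acyclic, the conjecture says that $R_F$ continues analytically to $\sigma=0$, where its modulus is $\tau(SZ,F)$. If $Z$ is orientable, this reads
\begin{equation}\label{eqFried}
|R_F(0)|=\tau(Z,F)^2 .
\end{equation}
When $\dim Z\geq3$, every flat bundle on $SZ$ comes from $Z$.

\subsection{Results of Moscovici--Stanton and Shen}
We use the following statement, which is contained in \cite[Theorems 0.1, 3.3, 4.3, and Section 4.5]{Sh21}. Its first part is due to \cite{MS,BMZ}.

\begin{thm}\label{thmShen}
Let $G$ be a linear connected reductive group with compact centre, maximal compact subgroup $K$, and fundamental rank $\delta$. Let $\Gamma\subset G$ be a torsion free cocompact lattice, and let $Z=\Gamma\bs G/K$. Let $E$ be the tensor product of a unitarily flat bundle with the flat bundle defined by a finite dimensional representation of $G$. Assume that $E$ is acyclic.
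If $\delta\geq2$, then $\tau(Z,E)=1$. If $\delta=1$, then $R_E$ is meromorphic on $\bC$ and $|R_E(0)|=\tau(Z,E)^2$.
\end{thm}

\subsection{The main results of the article}\label{sMain}
Let $G$ be any connected Lie group, and let $L\subset G$ be a compact connected subgroup. Let $\Gamma\subset G$ be a cocompact lattice which acts freely on $G/L$. Put
\begin{equation}
Z=\Gamma\bs G/L,\qquad m=\dim Z,
\end{equation}
and equip $Z$ with the metric induced by an arbitrary $G$-invariant metric on $G/L$. We call $\Gamma$ \emph{neat} if no element of $\Ad(\Gamma)$ has an eigenvalue which is a root of unity other than $1$.

Let $T\subset L$ be a maximal torus, and let $w$ be the order of the Weyl group of $L$. Set
\begin{equation}
\fg_0=\fg^T/\ft,\qquad \delta=\operatorname{rank}\fg_0,
\end{equation}
where the rank is the dimension of a Cartan subalgebra. In the setting of Theorem \ref{thmShen}, $\delta$ is the fundamental rank. If $m$ is odd, $\delta=1$ and $\fg_0$ is solvable, then $[\fg_0,\fg_0]$ has codimension one and even dimension, and we put
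\begin{equation}\label{eqsign}
\e=\sgn\det\big(\ad(v)|_{[\fg_0,\fg_0]}\big),\qquad v\in\fg_0\smallsetminus[\fg_0,\fg_0].
\end{equation}
This does not depend on $v$. In all other cases, we put $\e=1$.

\begin{thm}\label{thm1}
Assume that $\fg$ is reductive or that $\Gamma$ is neat. Let $F$ be an acyclic unitarily flat bundle on $Z$. Then the series in \eqref{eqR} converges for $\operatorname{Re}\sigma\gg1$, the power $R_F^w$ extends meromorphically to $\bC$ and is regular at $0$, and
\begin{equation}\label{eqmain}
|R_F(0)|=\tau(Z,F)^{2\e}.
\end{equation}
\end{thm}

If $\fg$ is reductive, so is $\fg_0$, and hence $\e=1$.

\begin{cor}
If $\fg$ is reductive, Fried's formula \eqref{eqFried} holds for every $L$, every $\Gamma$, and every invariant metric.
\end{cor}

The universal cover of a closed locally homogeneous manifold is homogeneous \cite{Si}. Its isometry group has finitely many components, and the identity component has connected stabilisers. Moreover, a finitely generated linear group has a neat subgroup of finite index \cite[Theorem 6.11]{Ra}. This gives the corrected conjecture in general.

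\begin{cor}\label{cor2}
Let $Z$ be any closed connected locally homogeneous Riemannian manifold. There is a finite cover $Z'\to Z$ such that \eqref{eqmain} holds on every finite cover of $Z'$, for every acyclic unitarily flat bundle. The sign $\e$ depends only on the universal cover of $Z$.
\end{cor}

Both corrections are already necessary in dimension three.

\begin{thm}\label{thm2}
\begin{enumerate}
\item[i)] Let $Z=\Gamma\bs\mathrm{Sol}$ be compact, with any left invariant metric. There is a unitarily flat line bundle $F$ such that, on every finite cover of $Z$, the pull back of $F$ is acyclic and $R_F(0)=\tau^{-2}\neq\tau^2$.
\item[ii)] Let $Z$ be the manifold of tangent lines of a closed oriented surface of genus different from $1$. There is an acyclic orthogonally flat line bundle $F$ on $Z$ such that $R_F(0)$ takes a continuum of positive values as the locally homogeneous metric on $Z$ varies.
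\end{enumerate}
\end{thm}

We do not know whether neatness can be dropped from Theorem \ref{thm1}. The example in ii) violates the connectedness of $L$ instead.

\subsection{Proof of Theorem \ref{thm1}}
The proof has three steps.

\subsubsection{Localisation}
There is no usable description of the closed geodesics of $Z$. We perturb the flow among $G$-invariant flows, and show that almost all closed orbits disappear. This yields an exact formula (Theorem \ref{thmprod}). If $\delta\geq2$, then $R_F=1$. If $\delta=1$, then $R_F^w$ is a product of at most six zeta functions of one parameter subgroups acting on $\Gamma\bs G/T$, with exponents $\pm1$. The exponents are indices of stationary solutions of the Euler equation, and they produce the sign $\e$. The perturbation uses Field's equivariant Kupka--Smale theorem \cite{Fi}, and the splitting of an equivariant flow into a normal flow and a drift, as in Krupa \cite{Kr}.

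\subsubsection{One parameter subgroups}
Suspensions and isometric flows are treated by the combinatorial methods of Milnor and Fried. In the other cases, $\Gamma\bs G/T$ fibres by nilmanifolds over a reductive quotient, once a compact factor has been removed. The cohomology of the fibres gives precisely the twists in Theorem \ref{thmShen}.

\subsubsection{A cancellation}
If $\fg_0$ contains $\sltwo$, the product formula contains a quotient $\zeta(c\sigma)/\zeta(c'\sigma)$, where $c/c'$ depends on the metric. It has value $1$ at the origin provided that $\zeta$ has no zero or pole there. We deduce this from acyclicity. We use a Lefschetz formula in the manner of Juhl \cite{Ju} and Deitmar \cite{De}, and the theorem of Salamanca-Riba \cite{SR}, whose relevance to the Fried conjecture was discovered by Shen \cite{Sh18}.

\subsection{The organisation of the article}
Section \ref{S1} contains general facts on the Fuller index and torsion. In Section \ref{S2}, we prove the product formula. Section \ref{S3} treats hyperbolic one parameter subgroups of reductive groups. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{S4} and \ref{S5}.

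\subsection{Notation}
Lie algebras are denoted by the corresponding gothic letters, and a group as a superscript indicates fixed points. Flat bundles keep their names when pulled back. For a meromorphic function $f$, we put $\ol f(\sigma)=\ol{f(\ol\sigma)}$.

\section{The Fuller index and the torsion}\label{S1}
This section collects the facts which do not involve Lie groups. In Section \ref{sFuller}, we recall the Fuller index. In Section \ref{sFib}, we consider fibrations. In Section \ref{sElem}, we give two elementary cases of Fried's formula.

\subsection{The counting function}\label{sFuller}
Let $X$ be a nowhere vanishing vector field on a closed manifold $M$, and let $F$ be a flat bundle. A closed orbit $c$, possibly iterated, has a period $\ell_c$, a multiplicity $m_c$, and a linearised Poincar\'e map $P_c$. Let $\rho(c)$ be the inverse of the parallel transport along $c$. If $t>0$ is not a period of $X$, put
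\begin{equation}
I(X,F;t)=\sum_{\ell_c<t}\frac{\sgn\det(1-P_c)}{m_c}\Tr\rho(c),
\end{equation}
where $c$ runs over the closed orbits of a generic small perturbation of $X$. By Fuller's theorem \cite{Fu}, applied in each free homotopy class, the sum does not depend on the perturbation. It is therefore locally constant on the open set of pairs $(X,t)$ where it is defined. The Fuller index of an isolated compact set of closed orbits is defined in the same way, without the trace. Identities between counting functions are understood away from the periods. We set
\begin{equation}
\zeta(X,F;\sigma)=\exp\int_0^\infty e^{-\sigma t}\,dI(X,F;t),\qquad
\Xi(X,F)=\zeta(X,F)\,\ol\zeta(X,F).
\end{equation}
Thus $R_F$ is the function $\zeta$ of the geodesic flow. We use three standard properties (see \cite{Fu,Fr87}).
\begin{enumerate}
\item[(F1)] Let $M'\subset M$ be a closed invariant submanifold. If the normal Poincar\'e maps $P^\perp$ of its closed orbits do not have the eigenvalue $1$, then these orbits are counted as in $M'$, with the extra factor $\sgn\det(1-P^\perp)$.
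\item[(F2)] Let $B$ be a connected closed manifold of points of period $t$, whose normal return map $P^\perp$ does not have the eigenvalue $1$. Its Fuller index is $\sgn\det(1-P^\perp)\,\chi_{\rm orb}(B/S^1)$, where $S^1=\bR/t\bZ$.
\item[(F3)] If $M$ is orientable and $F$ is unitary, then $I(-X,F;t)=(-1)^{\dim M-1}\ol{I(X,F;t)}$.
\end{enumerate}

\subsection{Fibrations}\label{sFib}
Let $M\to B$ be a fibre bundle of closed connected manifolds, with fibre $\Phi$. Let $\cH^q$ be the flat bundle on $B$ with fibre $H^q(\Phi,F)$.

\begin{prop}\label{propfib}
\begin{enumerate}
\item[i)] If $X$ projects to a nowhere vanishing field $X_B$, then $I(X,F)=\sum_q(-1)^qI(X_B,\cH^q)$. If all the $\cH^q$ vanish, then $I(X,F)=0$ wherever it is defined.
\item[ii)] Assume that $F$ and the $\cH^q$ are unimodular, and that the $\cH^q$ are acyclic. If $\chi(B)=0$, then $\tau(M,F)=\prod_q\tau(B,\cH^q)^{(-1)^q}$. If all the $\cH^q$ vanish, then $\tau(M,F)=\tau(\Phi,F)^{\chi(B)}$.
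\end{enumerate}
\end{prop}
\begin{proof}
For i), perturb $X_B$ so that its closed orbits are nondegenerate and have periods different from $t$, and lift the perturbation. Over a primitive closed orbit, $X$ is the suspension of a diffeomorphism of $\Phi$. Apply (F1) and the Lefschetz formula to its iterates. Part ii) is the fibration formula for the Reidemeister torsion \cite{LST}.
\end{proof}

By a \emph{flag bundle} we mean a bundle with fibre $K/T$ and structure group $K$, where $K$ is compact and connected and $T$ is a maximal torus. The fibre is simply connected, and its cohomology lies in even degrees and has trivial monodromy. A flat bundle on $M$ then comes from $B$. By considering the lowest nonzero degree, we see that it is acyclic on $M$ if and only if it is acyclic on $B$. By Proposition \ref{propfib}, passing from $B$ to $M$ multiplies both $I$ and $\log\tau$ by the order of the Weyl group of $K$.

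\subsection{Suspensions and isometric flows}\label{sElem}
Part i) below is due to Milnor and Fried \cite{Mi68,Fr83}. Part ii) is a variant of Fried's calculation for Seifert flows \cite{Fr87}, in which the holonomies may have the eigenvalue $1$.

\begin{prop}\label{propelem}
Let $F$ be unitary and acyclic. Assume that either
\begin{enumerate}
\item[i)] there is a closed $1$-form $\alpha$ with $\alpha(X)=1$, or
\item[ii)] $X$ is a nowhere vanishing Killing field.
\end{enumerate}
Then the periods of $X$ form a discrete set, $\zeta(X,F)$ converges for $\operatorname{Re}\sigma\gg1$ and is meromorphic on $\bC$, and $|\zeta(X,F;0)|=\tau(M,F)$.
\end{prop}
\begin{proof}
i) The period $\ell_c=\int_c\alpha$ depends only on the free homotopy class, so the periods are discrete. Let $F_\sigma$ be the flat bundle with holonomy $e^{-\sigma\int_c\alpha}\rho(c)$. Approximating $\alpha$ by a rational form, we obtain a cross section $\Sigma$ of the flow, with return map $f$. For $\operatorname{Re}\sigma\gg1$, the Lefschetz formula gives
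\[
\zeta(X,F;\sigma)=\prod_q\det\big(1-f^*|_{C^q(\Sigma,F_\sigma)}\big)^{(-1)^{q+1}},
\]
where $f^*$ is induced by a cellular approximation. The right-hand side is the complex Reidemeister torsion of $(M,F_\sigma)$ \cite{Mi68,Fr83}. It is meromorphic in $\sigma$. It is holomorphic at $0$, with modulus $\tau(M,F)$, because $F_0=F$ is acyclic.

ii) The closure of the flow in the isometry group is a torus $\mathbb T$. Choose a smooth $\mathbb T$-equivariant cell decomposition of $M$ \cite{Il}. Each cell $D^d\times\mathbb T/H$ with $\dim\mathbb T/H=1$ determines a primitive closed orbit $c$, and we put $d_c=d$. The fixed sets of the flow satisfy (F2) with sign $+1$, since $P^\perp$ is orthogonal. Cells with orbits of higher dimension do not contribute to $\chi_{\rm orb}$. Thus $\zeta$ is the finite product
\begin{equation}\label{eqKill}
\zeta(X,F;\sigma)=\prod_c\det\big(1-e^{-\sigma\ell_c}\rho(c)\big)^{-(-1)^{d_c}}.
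\end{equation}
When $X$ moves slightly in the Lie algebra of $\mathbb T$, only the $\ell_c$ change, and they do so continuously. Hence we may assume that $X$ generates an effective action of $\mathbb T=\bR/\bZ$.

The holonomy in time $1$ is a flat automorphism of $F$, so we may assume that it is a scalar $\lambda$. If $\lambda\neq1$, all the circles $c$ are acyclic. By the multiplicativity of torsion \cite{Mi66}, $\tau(M,F)$ is then the modulus of \eqref{eqKill} at $0$.

Let $\lambda=1$. The spectral sequence of the filtration by equivariant skeleta has two rows, with terms $\bigoplus_cH^0(c,F)$ and $\bigoplus_cH^1(c,F)$. Integration along the action of $\bR/\bZ$ identifies the two rows as complexes. Since $F$ is acyclic, $E_2^{p,0}\simeq E_2^{p,1}\simeq E_2^{p+2,0}$, and so $E_2=0$. Choose bases of the two rows which correspond under this identification. The torsions of the rows then cancel. The action covers $c$ exactly $1/\ell_c$ times, so in these bases the torsion of $c$ is
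\[
\ell_c^{-n_c}\,|{\det}'(1-\rho(c))|^{-1},\qquad n_c=\dim H^0(c,F),
\]
where $\det'$ is the product of the nonzero eigenvalues. This is the modulus of the leading coefficient at $0$ of $\det(1-e^{-\sigma\ell_c}\rho(c))^{-1}$. Finally, $\sum_c(-1)^{d_c}n_c=0$, because the rows are acyclic. We conclude again by multiplicativity.
\end{proof}

\section{Localisation of the geodesic flow}\label{S2}
In this section, we express $R_F$ through one parameter subgroups of $G$. In Section \ref{sgen}, we show that many of these have no closed orbits. In Section \ref{spert}, we perturb the geodesic flow. The product formula is established in Section \ref{sprod}.

The data $G,L,\Gamma$ are as in Section \ref{sMain}, with no further assumption, and $F$ is any flat bundle on $Z$. We write $I(t)$ for the counting function of the geodesic flow, and put
\begin{equation}
Y=\Gamma\bs G/T .
\end{equation}
If $H\subset T$ is a closed subgroup and $\xi\in\fg^H$, right translation by $e^{t\xi}$ is a flow on $\Gamma\bs G/H$. We denote its generator by $\xi$ as well. It vanishes nowhere if $\xi\notin\fh$.

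\subsection{Homogeneous flows without closed orbits}\label{sgen}
Let $A$ be the identity component of the centraliser of $H$ in $G$. It contains $T$. A Cartan subalgebra of $\fg^T$ contains $\ft$, and is therefore its own normaliser in $\fg$. Hence it is a Cartan subalgebra of $\fg^H$, and
\begin{equation}\label{eqrank}
\operatorname{rank}(\fg^H/\fh)=\delta+\dim T-\dim H.
\end{equation}
Let $\Omega\subset A/H$ be the image of the set of elements of $A$ which are conjugate in $G$ to an element of $\Gamma$. The flow of $\xi$ has a closed orbit of period $t$ if and only if $e^{t\xi}\in\Omega$.

\begin{prop}\label{propgen}
\begin{enumerate}
\item[i)] If $\dim A/H>0$, almost every element of $A/H$ has no positive power in $\Omega$.
\item[ii)] If the rank \eqref{eqrank} is at least $2$, the $\xi\in\fg^H$ whose flow has no closed orbit are dense.
\item[iii)] If $\xi$ spans a Cartan subalgebra of $\fg^H/\fh$, its flow has at most countably many periods.
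\end{enumerate}
\end{prop}
\begin{proof}
The fixed set of the compact group $H$ in a conjugacy class of $G$ is a submanifold of this class. By averaging over $H$, its tangent spaces are the images of $\fg^H$, so the $A$-orbits in it are open. Hence $\Omega$ is a countable union of conjugacy classes of $A/H$.

On a connected Lie group of positive dimension, $\det(1-\Ad)$ vanishes on the image of the exponential map, and so everywhere. Thus conjugacy classes have measure zero. The power maps are analytic, and are local diffeomorphisms at $1$, so preimages of null sets are null. This proves i).

Let $\fc$ be a Cartan subalgebra of $\fg^H/\fh$. We claim that $\{\eta\in\fc:e^\eta\in\Omega\}$ has countable image in $\fc/[\fc,\fc]$. For $x\in\Omega$, the pairs $(\eta,a)\in\fc\times A/H$ with $e^\eta=axa^{-1}$ form a real analytic set, hence a countable union of connected manifolds. Along a smooth curve in this set, differentiation gives
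\[
\frac{1-e^{-\ad\eta}}{\ad\eta}\,\dot\eta\in\fc\cap\operatorname{Im}(1-e^{-\ad\eta}).
\]
By the Fitting decomposition, $\fc$ has an $\ad(\fc)$-invariant complement. So the intersection is contained in $[\fc,\fc]$. The left-hand side is congruent to $\dot\eta$ modulo $[\fc,\fc]$, and the claim follows.

The claim gives iii). If $\dim\fc\geq2$, then $\dim\fc/[\fc,\fc]\geq2$, since $\fc$ is nilpotent. Any $\xi\in\fc$ whose image avoids a certain countable union of lines then has no closed orbit. The union of the Cartan subalgebras is dense, which gives ii).
\end{proof}

By the local constancy of the counting function, ii) implies that
\begin{equation}\label{eqzero}
\text{if the rank \eqref{eqrank} is at least $2$, then $I(\xi,E)=0$}
\end{equation}
for every $\xi\in\fg^H\smallsetminus\fh$ and every flat bundle $E$ on $\Gamma\bs G/H$.

\subsection{An invariant perturbation}\label{spert}
Write $\fg=\fl\oplus\fq$, with $\fq$ invariant under $L$. The metric is a scalar product on $\fq$. Let $S\subset\fq$ be the unit sphere. The geodesic flow on $SZ=\Gamma\bs G\times_LS$ is induced by the system
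\begin{equation}\label{eqsys}
\dot g=g\,\xi(v),\qquad\dot v=U(v)
\end{equation}
on $G\times S$, where $\xi(v)=v$ and $U$ is the Euler field,
\begin{equation}\label{eqEuler}
\langle U(v),x\rangle=\langle v,[v,x]_\fq\rangle,\qquad x\in\fq.
\end{equation}
The same system defines a flow on the flag bundle $\Gamma\bs G\times_TS$ over $SZ$, with counting function $wI$. More generally, any $T$-invariant vector field $U$ on $S$ and any $T$-equivariant map $\xi:S\to\fg$ define a flow on this manifold. Fix a number $t$ which is not the length of a closed geodesic. We may perturb $(U,\xi)$ without changing $wI(t)$.

A relative equilibrium of $U$ is a $T$-orbit which is invariant under the flow. A relative periodic orbit is the $T$-saturation of a trajectory whose image in $S/T$ is periodic and not constant. By Field's theorem \cite{Fi}, after a $C^\infty$-small invariant perturbation of $U$, all of these are normally hyperbolic. The points $v$ whose trajectory meets $Tv$ at some time in $(0,t]$ form a compact set, in which each $T\times\bR$-orbit is isolated. So this set consists of finitely many such orbits. Every closed orbit of period at most $t$ in $\Gamma\bs G\times_TS$ lies over one of them.

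Take one of these orbits, and a point $v$ on it. Let $H\subset T$ be the stabiliser of $v$. Along the orbit, $\xi$ has values in $\fg^H$. Since $v\in\fq^H$, we have $\dim A/H>0$.

\emph{Relative periodic orbits.} The first return map on $\Gamma\bs G/H$ is right translation by an element $a\in A/H$. By perturbing $\xi$ near a short arc of the trajectory, we can move $a$ in a full neighbourhood. By Proposition \ref{propgen} i), we can thus remove all closed orbits over this orbit.

\emph{Relative equilibria.} Over $Tv$ lies an invariant submanifold $\Gamma\bs G/H$. The flow on it is generated by an element of $\fg^H$, which can be moved freely by perturbing $\xi$. The normal return map of a closed orbit of period $\ell$ has the form $he^{\ell D}$, where $h\in H$, and $D$ commutes with $H$ and has no imaginary eigenvalue. If $E^u$ is the unstable space of $D$, then
\[
\sgn\det(1-he^{\ell D})=(-1)^{\dim E^u}\det(h|_{E^u}).
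\]
Let $o$ be the flat real line bundle on $\Gamma\bs G/H$ defined by the character $\det(\cdot|_{E^u})$.

By (F1) and \eqref{eqzero}, we obtain a finite sum over relative equilibria,
\begin{equation}\label{eqloc}
wI(t)=\sum_j\e_jI(\xi_j,F\otimes o_j;t),\qquad\e_j=\pm1,
\end{equation}
where $\xi_j$ acts on $\Gamma\bs G/H_j$ and $\dim H_j=\dim T+\delta-1$.

If $H_j=T$, the relative equilibrium is a zero $v_j$ of $U$ on $S^T$. Then $\xi_j=\xi(v_j)$ and $o_j$ is trivial. Since the nontrivial irreducible real representations of $T$ have dimension $2$, $\e_j$ is the index at $v_j$ of the vector field $-U|_{S^T}$.

\subsection{The product formula}\label{sprod}
As $T$ is maximal in $L$, we have $\fg_0\simeq\fq^T$. So $S^T$ is the unit sphere of $\fg_0$, the unperturbed field $U|_{S^T}$ is the Euler field of $\fg_0$, and $\dim\fg_0\equiv m \pmod 2$.

Assume that $\delta=1$. Let $\fr=[\fg_0,\operatorname{rad}\fg_0]$. This ideal acts nilpotently in every finite dimensional representation. The quotient $\fs=\fg_0/\fr$ is nonzero and reductive, and its rank is at most that of $\fg_0$. Hence
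\begin{equation}
\fg_0=\fs\ltimes\fr,\qquad\fs\in\{\bR,\ \mathfrak{su}(2),\ \sltwo\}.
\end{equation}
We call $v\in\fg_0$ \emph{regular} if its image in $\fs$ is nonzero and, when $\fs=\sltwo$, not nilpotent. The eigenvalues of $\ad(v)$ depend only on this image, and the regular elements of $\fs$ are conjugate over $\bC$ up to scalars. Since $\delta=1$, it follows that for regular $v$ the map $\ad(v)|_\fr$ is invertible. Thus $\bR v$ is a Cartan subalgebra, and all the elements of $v+\fr$ are conjugate. Here and below, conjugacy refers to the identity component of the centraliser of $T$. This group acts on $Y$ on the right, so conjugate elements have the same counting function.

We now choose one or three unit vectors $v_i\in\fr^\perp\simeq\fs$, and signs $\e_i$.
\begin{itemize}
\item If $\fs=\bR$, let $v_1$ be a unit vector, and let $\e_1=\sgn\det(-\ad(v_1)|_\fr)$.
\item Otherwise, take an orthonormal basis with $[v_2,v_3]=\lambda_1v_1$, $[v_3,v_1]=\lambda_2v_2$ and $[v_1,v_2]=\lambda_3v_3$ in $\fs$ \cite{Mi76}. We may assume that $\lambda_1\leq\lambda_2\leq\lambda_3$ and $\lambda_2>0$. If $\fs=\mathfrak{su}(2)$, put $(\e_i)=(1,-1,1)$. If $\fs=\sltwo$, then $\lambda_1<0$, $v_1$ is elliptic, and $v_2,v_3$ are hyperbolic and conjugate up to a positive scalar. In this case put $(\e_i)=(1,-\eta,\eta)$, where $\eta=\sgn\det(\ad(v_2)|_\fr)$.
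\end{itemize}

\begin{thm}\label{thmprod}
If $\delta\geq2$, then $I=0$. If $\delta=1$, then
\begin{equation}\label{eqprod}
wI(t)=\sum_i\e_i\big(I(v_i,F;t)+(-1)^{m-1}I(-v_i,F;t)\big),
\end{equation}
where the flows on the right-hand side act on $Y$. This also holds separately in each free homotopy class.
\end{thm}
\begin{proof}
If $\delta\geq2$, the sum \eqref{eqloc} is empty. Let $\delta=1$, so that $H_j=T$ for all $j$. We may take the $\xi_j$ to be regular. They are as close as we wish to zeros of the unperturbed Euler field on $S^T$. By Proposition \ref{propgen} iii), we may assume that $t$ is not a period of any of the flows $\pm v_i$.

A regular element close to a non regular unit vector is conjugate to a small element of $\fs$. Its flow has no period in $(0,t]$. So only the regular zeros contribute.

By \eqref{eqEuler}, $U(v)=0$ means that $v\perp[v,\fg_0]$. If $v$ is regular, this forces $v\in\fr^\perp$. The space $\fr^\perp$ is invariant under $U$, and carries the Euler field of $\fs$. For $v\in\fr^\perp$ and $x,y\in\fr$, we have
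\[
\langle U(v+x),y\rangle=\langle x,[v,y]\rangle+O(|x|^2).
\]
Thus the normal derivative of $U$ at a regular zero is the transpose of $\ad(v)|_\fr$, which is invertible. It contributes the factor $\sgn\det(-\ad(v)|_\fr)$ to the index. If $\fs=\bR$, the regular zeros are $\pm v_1$, and $\dim\fr\equiv m-1\pmod 2$. This gives \eqref{eqprod}.

If $\dim\fs=3$, the weights of $\fs$ on $\fr$ are nonzero and symmetric. So $\dim\fr$ is even and $m$ is odd. The normal factor is $1$ at an elliptic vector, and $\eta$ at a hyperbolic one. On $\fr^\perp$, the Euler equation is $\dot x_1=(\lambda_2-\lambda_3)x_2x_3$, together with its cyclic permutations. By a preliminary small change of $U$, we may take $\lambda_1<\lambda_2<\lambda_3$ in this equation. The zeros on the $2$-sphere are then the $\pm v_i$, with indices $\sgn\prod_{j\neq i}(\lambda_i-\lambda_j)$, that is, $1,-1,1$. This gives \eqref{eqprod} again.

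The argument is unchanged if $\Tr\rho$ is replaced by any class function on $\pi_1(Z)$.
\end{proof}

The manifold $Y$ is orientable, and $\dim Y\equiv m\pmod2$. So if $\delta=1$ and $F$ is unitary, (F3) and \eqref{eqprod} give
\begin{equation}\label{eqRXi}
R_F^w=\prod_i\Xi(v_i,F)^{\e_i}.
\end{equation}

\section{Hyperbolic flows on reductive quotients}\label{S3}
Here we study $\zeta(b,E)$ on $Y=\Gamma\bs G/T$, when $G$ is reductive, $\ad(b)$ is diagonalisable over $\bR$, and $\ft\oplus\bR b$ is a Cartan subalgebra. In Section \ref{sfund}, this subalgebra is fundamental, and we compute the value at $0$. In Section \ref{sLef}, it is arbitrary, and we prove regularity at $0$.

Throughout, $E=F\otimes V$ is acyclic on $Y$, where $F$ is defined by a unitary representation $\rho$ of $\Gamma$, and $V$ is a finite dimensional representation of $G$. The centre of $G$ will be compact, so we may assume that $V$ is irreducible. Let $\Lambda$ be its Harish-Chandra parameter. Write
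\[
\fg=\ol\fu\oplus\fm\oplus\bR b\oplus\fu,
\]
where $\fu$ and $\ol\fu$ are the positive and negative eigenspaces of $\ad(b)$, and $\fm\supset\ft$ is the orthogonal complement of $b$ in its centraliser. Let $M$ be the connected subgroup with Lie algebra $\fm$, and let $W_M\subset W$ be the complex Weyl groups of $\fm$ and $\fg$. For $y\in Me^{\bR b}$, put
\begin{equation}
D(y)=\det\big(1-\Ad(y^{-1})|_{\fu\oplus\ol\fu}\big).
\end{equation}

\subsection{The fundamental Cartan subalgebra}\label{sfund}
Let $G,K,\Gamma,Z$ be as in Theorem \ref{thmShen}, with $\delta=1$. Let $\fg=\fp\oplus\fk$ be the Cartan decomposition, let $T$ be maximal in $K$, and let $b\in\fp^T$ be a unit vector. Theorem \ref{thmShen} determines the product of the zeta functions of $b$ and $-b$ at $0$. We need to separate the two factors.

\begin{prop}\label{propfund}
The functions $\Xi(\pm b,E)$ are meromorphic on $\bC$ and regular at $0$, and $|\Xi(\pm b,E;0)|=\tau(Y,E)^2$.
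\end{prop}
\begin{proof}
By \eqref{eqprod} with $L=K$, and by Theorem \ref{thmShen},
\begin{equation}\label{eqbb}
\zeta(b,E)\,\zeta(-b,E)=R_E^w,\qquad|R_E(0)|^w=\tau(Y,E)^2 .
\end{equation}
If an element of the normaliser $N_K(T)$ maps $b$ to $-b$, the two flows are conjugate over $Z$, and $w$ is even. Then $\zeta(\pm b,E)=R_E^{w/2}$, and we are done.

Assume that $N_K(T)$ fixes $b$. Then $b$ and $-b$ are not conjugate in $G$. Hence the classes $[\gamma]$ with $\gamma$ conjugate to some $e^{tb}k$, $k\in T$, $t\neq0$, fall into two disjoint families, according to the sign of $t$. These families are exchanged by inversion. By the last assertion of Theorem \ref{thmprod}, $w^{-1}\log\zeta(\pm b,E)$ is the part of $\log R_E$ with $\pm t>0$.

A fundamental Cartan subalgebra has no real roots. The Weyl character formula therefore gives, with a fixed overall sign,
\begin{equation}\label{eqWeyl}
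|D(e^{tb}k)|^{1/2}\Tr^V(e^{tb}k)=\pm\sum_{u}\sgn(u)\,e^{t\beta_u}\Tr\eta_u(k),\qquad\beta_u=(u\Lambda)(b).
\end{equation}
Here $u$ runs over the elements of $W$ for which $u\Lambda$ is $\fm$-dominant, and $\eta_u$ is the irreducible representation of $M$ with parameter $u\Lambda|_\ft$. The stabiliser of $b$ in $W$ is $W_M$. So the character of $\eta_u$ on $T$ is invariant under $N_K(T)$, and $\eta_u$ satisfies \cite[Assumption 3.5]{Sh21}. Let $Z_u$ be the associated Selberg zeta function,
\[
\log Z_u(\sigma)=-\sum_{\gamma\sim e^{tb}k}i(|t|,[\gamma])\,\frac{\Tr\rho(\gamma)\Tr\eta_u(k)}{|D(e^{tb}k)|^{1/2}}\,e^{-\sigma|t|}.
\]
For real $\sigma$, the two halves $\pm t>0$ of this sum are complex conjugate. By \eqref{eqWeyl},
\begin{equation}\label{eqXiZ}
\Xi(\pm b,E;\sigma)=\prod_uZ_u(\sigma\mp\beta_u)^{\kappa\sgn(u)},
\end{equation}
with a fixed $\kappa\in\{w,-w\}$.

By \cite[Theorem 3.9 and Section 4.5]{Sh21}, $Z_u$ is meromorphic and $Z_u(\sigma)=Z_u(-\sigma)e^{P_u(\sigma)}$, where $P_u$ is an odd polynomial. This polynomial comes from the identity term of the trace formula, and is a primitive of the Plancherel density of the corresponding fundamental series. By Harish-Chandra's formula for this density (see \cite[Section 5]{BV}),
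\[
P_u(\sigma)=c\int_0^\sigma\omega(u\Lambda|_\ft+\nu b^*)\,d\nu,
\]
where $\omega$ is the product of the positive coroots, $b^*$ is dual to $b$, and $c$ does not depend on $u$.

By \eqref{eqXiZ}, $\Xi(b,E;\sigma)/\Xi(-b,E;-\sigma)$ is the exponential of a polynomial. The constant term of this polynomial is proportional to
\begin{equation}\label{eqskew}
\sum_{u\in W}\sgn(u)\int_0^{(u\Lambda)(b)}\omega(u\Lambda|_\ft+\nu b^*)\,d\nu ,
\end{equation}
where we have used that the summand depends only on the coset $W_Mu$. As a function of $\Lambda$, \eqref{eqskew} is a $W$-skew homogeneous polynomial of degree $\deg\omega+1$, which does not involve the central component of $\Lambda$. It is therefore the product of $\omega$ with a $W$-invariant linear form on the span of the roots. Such a form is zero. So the quotient equals $1$ at $\sigma=0$, and the proposition follows from \eqref{eqbb}.
\end{proof}

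\subsection{A Lefschetz formula}\label{sLef}
Now let $G$ be a connected finite cover of a linear connected reductive group with compact centre. Let $T$ be a torus such that $\ft\oplus\bR b$ is a Cartan subalgebra. Let $\Gamma$ be a cocompact lattice acting freely on $G/T$. For neat torsion free lattices, meromorphic continuations of the following kind are due to Deitmar \cite{De}. Our lattice may have torsion, and we need to identify the divisor at $0$, so we give the argument.

\begin{prop}\label{propLef}
The function $\zeta(b,E)$ converges for $\operatorname{Re}\sigma\gg1$ and is meromorphic on $\bC$. It has neither a zero nor a pole at $0$.
\end{prop}
\begin{proof}
\emph{Step 1: closed orbits.} The point $\Gamma xT$ has period $t$ when $y=x^{-1}\gamma x\in e^{tb}T$ for some $\gamma\in\Gamma$. Let $y=e^{tb}k$. The identity component of the centraliser $G_y$ is $M_k^0e^{\bR b}$. A conjugacy class meets the Cartan subgroup in a discrete set, and $y$ is semisimple. So the periodic set consists of quotients of $G^0_y/T$, and these satisfy (F2) with sign $\sgn D(y)$.

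Give $M_k$ the signed Haar measure for which $T$ has mass one and $M_k/T$ carries its Euler density. Give $G_y$ the Haar measure which agrees on $G_y^0$ with the product of this measure and $dt$. By the Gauss--Bonnet theorem for orbifolds, $t\chi_{\rm orb}(B/S^1)$ is the corresponding volume of a component $B$. Hence, for $h\in C_c^\infty(0,\infty)$,
\begin{equation}\label{eqgeom}
\theta(h):=\int th(t)\,dI(b,E;t)=\sum_{[\gamma]}\ \sum_{\substack{y\in e^{tb}T,\ t>0\\ y\sim\gamma}}\vol(\Gamma_\gamma\bs G_\gamma)\Tr\rho(\gamma)\Tr^V(y)\sgn D(y)\,h(t).
\end{equation}

\emph{Step 2: the test function.} The torus $T$ is a compact Cartan subgroup of $M$. Let $K_M\supset T$ be a maximal compact subgroup of $M$. Let $e\in C_c^\infty(M)$ be an Euler--Poincar\'e function \cite{CD,La}, pulled back from the adjoint group and multiplied by the order of the Weyl group of $K_M$. It has the following properties. Its trace in an admissible representation $\pi_M$ of finite length is the Euler characteristic $\chi(\fm,T;\pi_M)$ of the relative Lie algebra cohomology. Its orbital integrals vanish at non elliptic semisimple elements. With the above measures, its orbital integral at $k\in T$ is the number of $M$-conjugates of $k$ in $T$.

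Choose $t_0$ such that for $t\geq t_0$ and $x\in\operatorname{supp}e$, the eigenvalues of $\Ad(xe^{tb})$ on $\ol\fu$ have modulus less than $1/2$. For $h$ supported in $(t_0,\infty)$ and $y=xe^{tb}$, put
\[
\phi(y)=h(t)\,e(x)\Tr^V(y)\,D(y).
\]
Fix $\chi\in C_c^\infty(G)$ with $\chi\geq0$ and integral $1$. The map $(g,y)\mapsto gyg^{-1}$ is a submersion where $D(y)\neq0$. It therefore pushes the density $\chi(g)\phi(y)\,dg\,dy$ forward to a density $f\,dg$, with $f\in C_c^\infty(G)$.

The transverse Jacobian of this map is $|D(y)|$. So the orbital integral of $f$ at $\gamma$ is the sum, over the $Me^{\bR b}$-classes of elements $y$ conjugate to $\gamma$ in $G$, of $|D(y)|^{-1}$ times the orbital integral of $\phi$ at $y$. All the elements of $\Gamma$ are semisimple. Write $L^2(\Gamma\bs G,\rho)=\bigoplus_\pi n(\pi)\pi$. By \eqref{eqgeom}, the Selberg trace formula for $f$ reads
\begin{equation}\label{eqtrace}
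\theta(h)=\sum_\pi n(\pi)\theta_\pi(h),\qquad\theta_\pi(h)=\Tr\pi(f)=\int\phi(y)\Theta_\pi(y)\,dy,
\end{equation}
where $\Theta_\pi$ is the character of $\pi$.

Invariant vector fields on $G$ lift through the submersion, with coefficients which are polynomial in $\Ad(g)^{\pm1}$, $\Ad(y)^{\pm1}$ and $D(y)^{-1}$. So the $L^1$-norms of the derivatives of $f$ are bounded by exponentially weighted norms of $h$. We apply to $f$ elements of the centre of the enveloping algebra, and a high power of an elliptic Laplacian on $\Gamma\bs G$. For each $N$, this gives a constant $C$ such that
\begin{equation}\label{eqest}
\sum_\pi n(\pi)(1+|\Lambda_\pi|)^N|\theta_\pi(h)|\leq C\sum_{j\leq C}\int|h^{(j)}(t)|e^{Ct}dt,
\end{equation}
where $\Lambda_\pi$ is the Harish-Chandra parameter of $\pi$. The same argument applies with trivial $\rho$ and $V$, with $|D|$ in place of $D$, and with a smooth majorant of $|e|$ in place of $e$. It shows that the total variation of $I(b,E;\cdot)$ grows at most exponentially. Thus $\zeta(b,E)$ converges for $\operatorname{Re}\sigma\gg1$, and \eqref{eqtrace} extends to functions $h$ with sufficiently fast exponential decay.

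\emph{Step 3: the characters.} By Hecht and Schmid \cite[Theorem 3.6]{HS}, on the support of $\phi$ the product $\Theta_\pi(y)\det(1-\Ad(y)|_{\ol\fu})$ is the alternating sum of the characters of the $H_q(\ol\fu,\pi)$. This determinant is the factor of $D(y)$ which comes from $\fu$. The product of the other factor with $\Tr^V(y)$ is the alternating sum of the characters of the $H^p(\ol\fu,V)$. Therefore
\begin{equation}\label{eqexp}
\theta_\pi(h)=\sum_\lambda m_\pi(\lambda)\int h(t)e^{\lambda t}dt,
\end{equation}
where
\[
m_\pi(\lambda)=\sum_{p,q}(-1)^{p+q}\chi\big(\fm,T;[H_q(\ol\fu,\pi)\otimes H^p(\ol\fu,V)]_\lambda\big)\in\bZ,
\]
and the subscript denotes a generalised eigenspace of $b$. By the Casselman--Osborne lemma \cite[Corollary 3.32]{HS}, the infinitesimal characters of the two factors lie in $W\Lambda_\pi+\varrho$ and $W\Lambda-\varrho$, where $\varrho$ is the half sum of the roots in $\ol\fu$. By Wigner's lemma \cite[Theorem I.5.3]{BW}, if $m_\pi(\lambda)\neq0$, then
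\begin{equation}\label{eqinf}
u\Lambda_\pi+u'\Lambda=\lambda b^*\qquad\text{for some }u,u'\in W.
\end{equation}
Only finitely many $\pi$ with $n(\pi)\neq0$ have their parameter in a given bounded set. Hence only finitely many pairs $(\pi,\lambda)$ with $\lambda$ in a given bounded set occur in \eqref{eqtrace} and \eqref{eqexp}.

\emph{Step 4: continuation.} Let $\psi$ be a smooth function, supported in $(t_0,\infty)$ and equal to $1$ for large $t$. Put $h_\sigma=\psi e^{-\sigma t}$. Up to an entire function, $-\zeta'/\zeta$ equals $\theta(h_\sigma)$. Let $p_\pi(z)=\prod(z-\lambda)$, where the product is over the $\lambda$ with $m_\pi(\lambda)\neq0$. By \eqref{eqexp},
\[
\theta_\pi(h_\sigma)=p_\pi(\sigma)^{-1}\,\theta_\pi\big(p_\pi(\sigma)h_\sigma-p_\pi(-\partial_t)h_\sigma\big).
\]
The last test function is a combination of the compactly supported functions $\psi^{(j)}e^{-\sigma t}$, $1\leq j\leq|W|^2$. By \eqref{eqinf}, its coefficients are polynomially bounded in $\sigma$ and $\Lambda_\pi$. For $\sigma$ in a compact set, $|p_\pi(\sigma)|\geq1$ for all but finitely many $\pi$. By \eqref{eqest}, the sum \eqref{eqtrace} thus converges to a meromorphic function on $\bC$. By \eqref{eqexp}, its poles are simple, with integer residues $\sum_\pi n(\pi)m_\pi(\lambda)$. So $\zeta(b,E)$ is meromorphic.

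\emph{Step 5: the origin.} Suppose that $n(\pi)m_\pi(0)\neq0$. By \eqref{eqinf}, $\pi$ has the infinitesimal character of $V^*$. For a group in the Harish-Chandra class, an irreducible unitary representation with the infinitesimal character of a finite dimensional representation $V^*$ is a module $A_\fq(\lambda)$, by Salamanca-Riba \cite{SR}. It then satisfies $H^\bullet(\fg,\fk;\pi\otimes V)\neq0$, by Vogan and Zuckerman \cite{VZ}. Here $K\supset T$ is a maximal compact subgroup. In the spectral sequence
\[
H^p(\fg,\fk;\pi\otimes V)\otimes H^q(\fk,\ft)\Longrightarrow H^{p+q}(\fg,\ft;\pi\otimes V),
\]
the nonzero term of lowest degree survives. But $H^\bullet(\fg,\ft;\pi\otimes V)$ is a direct summand of $H^\bullet(Y,E)=0$. This contradiction completes the proof.
\end{proof}

\section{The Fried formula on locally homogeneous manifolds}\label{S4}
We now prove Theorem \ref{thm1}. In Section \ref{sred}, we reduce it to a statement on $Y$. Section \ref{seasy} treats the cases covered by Proposition \ref{propelem}. In Section \ref{sstruct}, we construct a fibration by nilmanifolds in the two remaining cases, which are completed in Sections \ref{sI} and \ref{sII}.

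\subsection{A statement on $Y$}\label{sred}
Replace $G$ by the group of isometries which its universal cover induces on the universal cover of $G/L$. Since $L$ is connected, this group contains $\pi_1(Z)$. The hypotheses and $\fg_0$ are unchanged, and $w$ is replaced by a divisor. So we assume that $G/L$ is simply connected and that $G$ acts effectively on it. Then $\Gamma=\pi_1(Z)=\pi_1(Y)$, and $T$ contains no nontrivial central element of $G$. Let $F\neq0$ be unitary and acyclic.

\begin{thm}\label{thmY}
Assume that $\fg$ is reductive or that $\Gamma$ is neat.
\begin{enumerate}
\item[i)] If $\delta\neq1$, then $R_F=1$ and $\tau(Y,F)=1$.
\item[ii)] Let $\delta=1$, and let $v\in\fg_0$ be regular. Then $\Xi(v,F)$ converges for $\operatorname{Re}\sigma\gg1$ and is meromorphic on $\bC$, with no zero or pole at $0$. Unless $\fs=\sltwo$ and $v$ is hyperbolic, we have $|\Xi(v,F;0)|=\tau(Y,F)^2$.
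\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm1}]
Since $Y\to Z$ is a flag bundle, $\tau(Y,F)=\tau(Z,F)^w$. This settles the case $\delta\neq1$. For $\delta=1$, we use \eqref{eqRXi}. If $\fs=\bR$, we get $|R_F(0)|=\tau(Z,F)^{2\e_1}$. For odd $m$ we have $\e_1=\e$, and for even $m$ we have $\tau(Z,F)=1$. If $\fs=\mathfrak{su}(2)$, the three exponents add up to $1$. If $\fs=\sltwo$, then $\Xi(v_3,F;\sigma)=\Xi(v_2,F;c\sigma)$ for some $c>0$. These two factors have opposite exponents and are finite and nonzero at $0$, so they cancel there. The factor which remains has exponent $1$.
\end{proof}

It remains to prove Theorem \ref{thmY}. For $\delta\geq2$, we already know that $R_F=1$.

\subsection{Closed forms and elliptic elements}\label{seasy}
Suppose first that $\fg\neq[\fg,\fg]+\ft$. A nonzero linear form $\alpha$ which vanishes on $[\fg,\fg]+\ft$ defines a closed $1$-form on $Y$. Since $\fg=\fg^T+[\ft,\fg]$, it induces a nonzero character of $\fg_0$, and so $\delta\geq1$. Proposition \ref{propelem} i) applies to every $v\in\fg_0$ with $\alpha(v)\neq0$. If $\delta=1$, then $\fs=\bR$ and these $v$ are the regular elements. If $\delta\geq2$, we get $\tau(Y,F)=1$ from \eqref{eqzero}.

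Call $\xi\in\fg$ \emph{elliptic} if $\Ad(e^{\bR\xi})$ is relatively compact in $\mathrm{GL}(\fg)$. Suppose that $\fg^T\smallsetminus\ft$ contains an elliptic element $\xi$. Then $\delta\geq1$. The flow of $\xi$ preserves a $G$-invariant metric on $G/T$, so Proposition \ref{propelem} ii) applies to it. If $\delta\geq2$, we get $\tau(Y,F)=1$ as before.

If $\delta=1$ and $\fs=\bR$, then $\xi$ is regular. Indeed, otherwise $\ad(\xi)$ would be both nilpotent and semisimple on $\fg_0$, and $\xi$ would be a nonzero element of $\fr$ commuting with a regular element. So every regular element is conjugate to a multiple of $\xi$, and we are done.

If $\delta=1$ and $\dim\fs=3$, lift $\fs$ to a Levi subalgebra of $\fg^T$. The elliptic elements of $\fs$ are elliptic in $\fg$. This proves ii), except for hyperbolic $v$.

We are left with two cases, in both of which $\fg=[\fg,\fg]+\ft$:
\begin{enumerate}
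\item[(I)] $\delta=1$, $\fs=\sltwo$, and $v$ is hyperbolic;
\item[(II)] every elliptic element of $\fg^T$ lies in $\ft$.
\end{enumerate}

\subsection{A fibration by nilmanifolds}\label{sstruct}
In both cases the centre of $\fg$ lies in $\ft$. In case (I), this holds because $\fg_0$ has trivial centre. By effectiveness, the centre of $\fg$ is zero. Derived algebras and Lie algebras of compact groups are algebraic, so $\fg\simeq\ad[\fg,\fg]+\ad\ft$ is an algebraic subalgebra of $\mathfrak{gl}(\fg)$. Lifting the Levi decomposition of $\Ad(G)$, we obtain
\begin{equation}
G=N\rtimes G_1,\qquad T\subset G_1 .
\end{equation}
Here $N$ is the nilradical, and is simply connected, and $G_1$ covers a linear connected reductive group. The latter has compact centre, since $\fg_1=[\fg_1,\fg_1]+\ft$. In particular, all finite dimensional representations of $G_1$ are unimodular. It follows that $\dim N\neq1$, since otherwise $N$ would be central.

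In case (I), we have $\fg_1^T=\ft\oplus\fs$. So in both cases the centraliser of $\ft$ in a compact ideal of $\fg_1$ is contained in $\ft$. Hence
\begin{equation}\label{eqcompact}
\text{$T$ contains a maximal torus of each compact connected normal subgroup of $G_1$.}
\end{equation}

Let $C$ be the product of the compact simple factors of $G_1$ which centralise $N$. By \eqref{eqcompact}, the centre of $C$ lies in $T$, so it is trivial. Thus
\[
G=C\times G',\qquad T=T_C\times T',\qquad G'=N\rtimes G_1'.
\]
Every element of $C$ is conjugate into $T_C$. Therefore $\Gamma$ embeds as a cocompact lattice in $G'$, it acts freely on $G'/T'$, and $Y\to Y'=\Gamma\bs G'/T'$ is a flag bundle. The statements on $\tau$ and $\Xi$ in Theorem \ref{thmY} may thus be proved on $Y'$. We assume $C=1$ until the last step of Section \ref{sII}.

By a theorem of Mostow \cite{Mo} (see also \cite{Ge}), if no compact Levi factor of a connected Lie group acts trivially on the radical, then every lattice meets the nilradical in a lattice. So $\Delta=\Gamma\cap N$ is a lattice in $N$, and $\Gamma_1=\Gamma/\Delta$ is a cocompact lattice in $G_1$.

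The group $\Gamma_1$ acts freely on $G_1/T$. This is clear if $\fg$ is reductive, since then $N=1$. If $\Gamma$ is neat, suppose that the image $\gamma_1$ of $\gamma\in\Gamma$ is conjugate into $T$. Then $\gamma_1$ has finite order, and $\Ad(\gamma_1)$ has the same eigenvalues on $\fg$ as $\Ad(\gamma)$. Hence $\gamma_1$ is central in $G$, and so is trivial.

We thus have a fibre bundle
\begin{equation}\label{eqnil}
\Delta\bs N\longrightarrow Y\longrightarrow Y_1=\Gamma_1\bs G_1/T .
\end{equation}
Write $\rho=\rho_1\oplus\rho_2$, where $\rho_1$ is the space of $\Delta$-invariants, and let $F=F_1\oplus F_2$ accordingly. A finite dimensional unitary representation of a finitely generated nilpotent group is acyclic if it has no invariants. So $F_2$ is acyclic on the fibres. By Nomizu's theorem \cite{No}, the cohomology bundles of \eqref{eqnil} are
\begin{equation}
E_q=F_1\otimes H^q(\fn,\bC),
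\end{equation}
where $\Gamma_1$ acts on $H^q(\fn,\bC)$ through $G_1$.

\begin{prop}\label{propnil}
Each $E_q$ is acyclic on $Y_1$. For $b\in\fg_1^T\smallsetminus\ft$, we have
\[
\tau(Y,F)=\prod_q\tau(Y_1,E_q)^{(-1)^q},\qquad I(b,F)=\sum_q(-1)^qI(b,E_q).
\]
\end{prop}
\begin{proof}
By Nomizu's theorem and the Leray spectral sequence, $H^\bullet(Y,F)$ is the $(\fg,\ft)$-cohomology of $C^\infty(\Gamma_1\bs G_1,\rho_1)$. Since $\fg=\fn\rtimes\fg_1$, it is computed by the total complex of
\[
C^\bullet\big(\fg_1,\ft;C^\infty(\Gamma_1\bs G_1,\rho_1)\otimes\Lambda^\bullet\fn^*\big).
\]
By complete reducibility, the complex of $G_1$-modules $\Lambda^\bullet\fn^*$ is the direct sum of its cohomology and a contractible complex. So $H^\bullet(Y,F)=\bigoplus_qH^{\bullet-q}(Y_1,E_q)$, and the $E_q$ are acyclic.

If $F_2\neq0$, then $\dim N\geq2$. The first paragraph of Section \ref{seasy}, applied to the group $N$, gives $\tau(\Delta\bs N,F_2)=1$. If $F_1\neq0$, then $\chi(Y_1)=0$, since $E_0=F_1$ is acyclic. Both formulas now follow from Proposition \ref{propfib}, applied to $F_1$ and $F_2$.
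\end{proof}

\subsection{Proof of Theorem \ref{thmY} in case (I)}\label{sI}
The element $v$ is conjugate to a hyperbolic element $b\in\fs\subset\fg_1$, and $\ft\oplus\bR b$ is a Cartan subalgebra of $\fg_1$. Let $Z_G\subset G_1$ be the centre of $G$. If $Z_G$ is finite, the result follows from Propositions \ref{propnil} and \ref{propLef}. In general, it is enough to show that $Z_G\cap\ker\rho_1$ has finite index in $Z_G$. Indeed, we can then divide $G_1$ and $\Gamma_1$ by this subgroup without changing $Y_1$ or the $E_q$.

Let $K_0$ be the maximal compact connected normal subgroup of $G_1$. Let $G_{\rm nc}$ be the product of the noncompact simple factors, so that $G_1/G_{\rm nc}$ is compact. By \eqref{eqcompact}, $\Gamma_1\cap K_0=1$. Hence $\Gamma_1$ is a cocompact lattice in the semisimple group $G_1/K_0$, which has no compact factors. It therefore contains a subgroup $A$ of finite index in the centre of this group \cite[Corollary 5.17]{Ra}.

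Consider the central extension $A\to\Gamma_1\to\Gamma_1/A$. A nonzero homomorphism $A\to\bR$ transgresses to the class of a nonzero invariant $2$-form on the symmetric space of $G_{\rm nc}$. Such a form is harmonic, so its class on the compact quotient is nonzero. Hence no such homomorphism extends to $\Gamma_1$, and $A$ has finite image in $H_1(\Gamma_1,\bZ)$. Taking determinants on isotypic subspaces, we see that $A$ has finite image in every finite dimensional unitary representation of $\Gamma_1$.

Apply this to $\rho_1$ and to $\Gamma_1\to G_1/G_{\rm nc}$. We find that $\ker\rho_1$ contains a subgroup of finite index in the centre of $G_{\rm nc}$. This centre is commensurable with $Z_G$. \qed

\subsection{Proof of Theorem \ref{thmY} in case (II)}\label{sII}
Here $\Ad(T)$ is a maximal torus of a maximal compact subgroup of $\Ad(G)$. So $\pi_1(\Ad T)\to\pi_1(\Ad G)$ is onto, the centre of $G$ lies in $T$, and $G=\Ad(G)$. Hence $G_1$ is linear, and $T$ is maximal in a maximal compact subgroup $K\subset G_1$. As $\Gamma_1$ acts freely on $G_1/T$, it is torsion free, and $Y_1$ is a flag bundle over $Z_1=\Gamma_1\bs G_1/K$. Let $\delta_1\leq\delta$ be the fundamental rank of $G_1$.

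\emph{The case $\delta_1\geq2$.} By Theorem \ref{thmShen} and Proposition \ref{propnil}, $\tau(Y,F)=1$.

\emph{The case $\delta_1=1$.} Let $b\in\fg_1$ be as in Section \ref{sfund}. By Propositions \ref{propfund} and \ref{propnil}, the functions $\Xi(\pm b,F)$ are meromorphic, and $|\Xi(\pm b,F;0)|=\tau(Y,F)^2$. If $\delta=1$, every regular element is conjugate to a multiple of $b$. If $\delta\geq2$, then $\tau(Y,F)=1$ by \eqref{eqzero}.

\emph{The case $\delta_1=0$.} By Hirzebruch's proportionality principle, $\chi(Y_1)\neq0$. So $F_1=0$, $\dim N\geq2$, and $\tau(Y,F)=1$ by Proposition \ref{propnil}. It remains to show that the zeta functions are trivial when $\delta\leq1$.

If $\delta=1$, then $\fg_0=\fn^T$. The flow of $v$ is tangent to the fibres of \eqref{eqnil}, and acts on each of them by a one parameter subgroup of $N$. Add to it a lift of the gradient of a small Morse function on $Y_1$. The closed orbits then lie in finitely many fibres. By Proposition \ref{propgen} ii) for the group $N$, a further small perturbation removes them. So $I(v,F)=0$.

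Finally, let $\delta=0$. We restore the factor $C$, and show that each term of \eqref{eqloc} vanishes. Consider a flow $\xi$ on $\Gamma\bs G/H$ which occurs there, and let $H'$ be the projection of $H$ to $T'$.

If $H'\neq T'$, we add to $\xi$ a small generic element of $\ft$. The flow then projects to a nowhere vanishing flow on $\Gamma_1\bs G_1'/H'$. Each fibre of this projection is a bundle over $\Delta\bs N$ with fibre $C/(C\cap H)$. Its monodromy lies in the connected group $C$, and so acts trivially on the cohomology with coefficients in $o$. Since $F$ is acyclic on $\Delta\bs N$, the bundle $F\otimes o$ is acyclic on the fibres. Thus $I(\xi,F\otimes o)=0$ by Proposition \ref{propfib}.

If $H'=T'$, the component of $\xi$ in $\fg'$ lies in $(\fg')^{T'}=\ft'$. So the flow is tangent to the fibres of $\Gamma\bs G/H\to Y'$. As $F$ is acyclic on $Y'$, we have $\chi(Y')=0$, and $Y'$ carries a nowhere vanishing vector field. A small multiple of this field has no period in $(0,t]$. Adding a lift of it to $\xi$ removes all closed orbits of period at most $t$.

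Hence $R_F=1$. This completes the proofs of Theorems \ref{thmY} and \ref{thm1}. \qed

\section{Counterexamples to the original conjecture}\label{S5}
We prove the two parts of Theorem \ref{thm2} in Sections \ref{sSol} and \ref{sLines}.

\subsection{The sign}\label{sSol}
Let $G=\mathrm{Sol}=\bR^2\rtimes\bR$ and $L=1$. Then $\fg_0=\fg$ and $\delta=1$. The eigenvalues of $\ad(v)$ on $\bR^2$ have opposite signs, so $\e=-1$. The manifold $Z$ is the mapping torus of a matrix $A\in\mathrm{SL}_2(\bZ)$ with $\Tr A>2$. The flows $\pm v_1$ are the suspensions of $A^{\pm1}$, with a constant return time $\ell$ which depends on the metric.

Let $F$ be pulled back from the base circle, with holonomy $z$, where $|z|=1$ and $z$ is not a root of unity. By the Wang sequence, $F$ is acyclic. By Proposition \ref{propfib} and \eqref{eqRXi},
\[
\tau(Z,F)=\frac{|\det(1-zA)|}{|1-z|^2}=\frac{\Tr A-2\operatorname{Re}z}{2-2\operatorname{Re}z}>1,\qquad
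R_F(\sigma)=\prod_{\pm}\frac{(1-z^{\pm1}e^{-\sigma\ell})^2}{\det(1-z^{\pm1}e^{-\sigma\ell}A)}.
\]
Hence $R_F(0)=\tau(Z,F)^{-2}$. On a finite cover, the same formulas hold with $(A^k,z^k,k\ell)$ in place of $(A,z,\ell)$, for some $k\geq1$. This proves i). \qed

\subsection{The finite cover}\label{sLines}
Let $\Sigma$ be a closed oriented surface of constant curvature $\kappa=\pm1$, with Euler characteristic $\chi\neq0$. Then $S\Sigma=\Gamma\bs G$, where $G$ is $\mathrm{SO}(3)$ or $\mathrm{PSL}_2(\bR)$. The standard frame satisfies
\[
[X_2,X_3]=X_1,\qquad[X_3,X_1]=X_2,\qquad[X_1,X_2]=\kappa X_3,
\]
where $X_1$ generates the geodesic flow of $\Sigma$ and $X_3$ rotates the fibres. The manifold of tangent lines is $Z=\Gamma\bs G/L$, where $L=\{1,e^{\pi X_3}\}$ is not connected. Take $0<a_3<a_1<a_2$, and declare the vectors $v_i=X_i/a_i$ to be orthonormal. The nontrivial element of $L$ acts by $\operatorname{diag}(-1,-1,1)$, so this defines a locally homogeneous metric on $Z$.

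Let $F$ be the sign bundle of the double cover $S\Sigma\to Z$. Its holonomy along the fibres of $Z\to\Sigma$ is $-1$. So $F$ is acyclic, and $\tau(Z,F)=2^{-\chi}$ by Proposition \ref{propfib}.

We apply the perturbation of Section \ref{spert} directly on $SZ=\Gamma\bs G\times_LS$, with $L$ in place of $T$. Points on relative periodic orbits have trivial stabiliser, so Proposition \ref{propgen} i) again removes the closed orbits over them. The structure constants $\lambda_i$ are positively proportional to $a_1^2,a_2^2,\kappa a_3^2$. Hence the Euler field has two saddles $\pm v_1$, and four centres $\pm v_2,\pm v_3$. We compute their contributions by (F1).

The points $\pm v_3$ are fixed by $L$. Each gives a copy of $Z$, on which the flow rotates the fibres with period $\pi a_3$. The normal sign is $+1$, since the linearisation has non real eigenvalues. So each contributes $(1+e^{-\pi a_3\sigma})^{-\chi}$.

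For $i=1,2$, the points $\pm v_i$ are exchanged by $L$. Together they give one copy of $S\Sigma$, on which $F$ is trivial, and the flow is conjugate to the geodesic flow of $\Sigma$ at speed $1/a_i$. The normal sign is $-1$ for $i=1$, and $+1$ for $i=2$. With $\zeta_\Sigma=\zeta(X_1,\bC)$, we obtain
\begin{equation}
R_F(\sigma)=\big(1+e^{-\pi a_3\sigma}\big)^{-2\chi}\,\frac{\zeta_\Sigma(a_2\sigma)}{\zeta_\Sigma(a_1\sigma)} .
\end{equation}
On the sphere, $\zeta_\Sigma(\sigma)=(1-e^{-2\pi\sigma})^{-2}$. On a hyperbolic surface, $\zeta_\Sigma(\sigma)=\prod_c(1-e^{-\sigma\ell_c})$, where $c$ runs over the primitive oriented closed geodesics. This function is meromorphic and has order $-\chi$ at $0$ \cite{Fr86b}. In both cases,
\begin{equation}
R_F(0)=\Big(\frac{a_1}{a_2}\Big)^{\chi}\tau(Z,F)^2 .
\end{equation}
This proves ii). \qed

\end{document}
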